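\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,hcentering,vcentering]{geometry}
\usepackage{hyperref}

\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\bd}{\partial_\infty}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Pj}{\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
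\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\title{Random walks on linear groups and boundaries of CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a countable group $\Gamma$ and an \emph{admissible} probability measure $\mu$ on it, that is, one whose support generates $\Gamma$ as a semigroup. Multiplying independent elements of law $\mu$ gives the random walk $Z_n=g_1\cdots g_n$. Its Poisson boundary is the probability $\Gamma$-space that represents all bounded $\mu$-harmonic functions, and it records the whole behaviour of the walk at infinity. The construction is abstract, and the identification problem asks for a geometric model.

If $\Gamma$ acts on a $\cat$ space $X$, the first candidate is the visual boundary $\bd X$. Karlsson and Margulis \cite{KM} showed that it is the right one for proper actions with at most exponential growth, when $\mu$ has finite first moment and positive drift. Le Bars \cite{LB} proved that the walk converges to $\bd X$ for every non-elementary action with a rank one isometry on a proper space. He asked for conditions under which the limit is the full Poisson boundary when the action is not geometric \cite[Section 5.2]{LB}. For proper actions with a rank one isometry, Chawla, Forghani, Frisch and Tiozzo \cite{CFFT1} have since shown that it suffices for the entropy $H(\mu)=-\sum_g\mu(g)\log\mu(g)$ to be finite. By work of Chawla and Frisch \cite{CF}, this assumption cannot be removed, even for a free group.

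In this paper we treat actions that are not proper and have no rank one isometry. The classical supply of such actions comes from linear groups: a subgroup of $\GL_n(K)$ acts on a symmetric space or a building for each absolute value of the field $K$. The study of their boundaries goes back to Furstenberg \cite{Fu71}. For discrete subgroups of semisimple Lie groups, the Poisson boundary was identified by Ledrappier \cite{Le} under a first moment condition, by Kaimanovich \cite{Ka} under a logarithmic one, and by Chawla, Forghani, Frisch and Tiozzo \cite{CFFT2} for Zariski dense subgroups under finite entropy alone. Brofferio and Schapira \cite{BS} treated $\GL_n(\Q)$ under a first moment condition, using all the places of $\Q$.

These results all rely on discreteness in a locally compact group, which a general linear group does not offer. For instance, $\SL_3(\Z[t])$ acts on the building of $\SL_3(\Q((1/t)))$. This building is not locally compact, it contains no rank one geodesic, and the vertex stabilizers are infinite. As far as we know, the Poisson boundary of this group had not been described even for finitely supported measures.

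Our main result solves the identification problem for all finitely generated reductive linear groups, in any characteristic, and for all measures of finite entropy.

\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated subgroup of $\GL_n$ over an arbitrary field, not virtually abelian. Assume that the Zariski closure of $\Gamma$ is reductive, or that $\Gamma$ has no infinite solvable normal subgroup. Then $\Gamma$ acts by isometries on a finite product $X$ of symmetric spaces and Euclidean buildings, and preserves a subset $Y\subseteq\bd X$ with the following properties.
\begin{enumerate}
\item $Y$ is a finite product of projective spaces over complete valued fields.
\item For every admissible $\mu$, there is a unique $\mu$-stationary probability measure $\nu$ on $Y$.
\item If $H(\mu)<\infty$, then $(Y,\nu)$ is the Poisson boundary of $(\Gamma,\mu)$.
\end{enumerate}
\end{thm}

The space $Y$ does not depend on $\mu$, and no moment or symmetry is required. The first hypothesis holds for every absolutely irreducible group of matrices. Groups with a large solvable normal subgroup are of a different nature, see \cite{EF,FS}, and are not treated here.

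Theorem \ref{main} follows from a more explicit statement. By a \emph{place} of a field $K$ we mean a non-trivial absolute value $v$ that is archimedean or discrete. We write $K_v$ for the completion and $k_v$ for the completed algebraic closure of $K_v$.

\begin{thm}\label{flags}
Let $\bG$ be a split semisimple group of adjoint type over a finitely generated field $K$, and let $\Gamma<\bG(K)$ be finitely generated and Zariski dense. For a place $v$, let $\bQ_v$ be the parabolic subgroup defined by the simple roots that are unbounded on the Cartan projection of $\Gamma$ at $v$. There is a finite set $S$ of places of $K$ such that, for every admissible $\mu$, the space
\[
\Fl=\prod_{v\in S}\bG(k_v)/\bQ_v(k_v)
\]
carries a unique $\mu$-stationary measure $\nu$. If $H(\mu)<\infty$, then $(\Fl,\nu)$ is the Poisson boundary of $(\Gamma,\mu)$.
\end{thm}

The set $S$ is constructed in Section \ref{sec places}. It can be very small.

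\begin{cor}\label{universal}
Let $n\geq3$ and $d\geq1$, and let $K_\infty$ be the completion of $\Q(t_1,\dots,t_d)$ for the total degree. For every admissible measure of finite entropy on $\SL_n(\Z[t_1,\dots,t_d])$, the Poisson boundary is the space of full flags of $K_\infty^n$ with its unique stationary measure.
\end{cor}

A second consequence concerns the asymptotic entropy $h(\mu)=\lim_n H(\mu^{*n})/n$.

\begin{cor}\label{continuity}
Let $\Gamma$ be as in Theorem \ref{flags}, and let $\mu_j,\mu$ be admissible measures of finite entropy. If $\mu_j\to\mu$ pointwise and $H(\mu_j)\to H(\mu)$, then $h(\mu_j)\to h(\mu)$.
\end{cor}

The main tool is a criterion for maximality of a boundary (Theorem \ref{criterion}), valid for any countable group. Like the strip criterion of Kaimanovich \cite{Ka}, it uses the limit points of the walk in the past and in the future. They span a flat, and one tries to locate $Z_n$ along this flat. The idea of showing that the displacement along the flat has sublinear entropy is the pin-down method of \cite{CFFT1,CFFT2}. We obtain it without any geometry, from the following remark. The displacement during a time interval can be computed from the increments in this interval and the past, and also from the same increments and the future. Since past and future are independent, it is nearly determined by the increments. In place of properness, the criterion asks for a finiteness condition of a measurable nature. This gives one answer to the question of Le Bars (Corollary \ref{rankone}).

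To apply the criterion we need two more ingredients. The first is the contraction theory of Furstenberg and of Guivarc'h and Raugi \cite{Fu73,GR,BQ}, over fields that are not locally compact. Boundary maps over such fields were constructed by Bader, Duchesne and L\'ecureux \cite{BDL}; we give a short direct proof of the convergence statement that we need. The second is the finiteness condition. It plays the role of weak proper discontinuity in \cite{CFFT1,MT}, and we derive it from the finite dimension of Riemann--Roch spaces. Using the divisors of a projective model to control a linear group is a familiar device, see for instance \cite{GHW}.

Section \ref{sec background} collects the background. Section \ref{sec stationary} constructs the stationary measure, and Section \ref{sec criterion} proves the criterion. Section \ref{sec identification} contains the proofs of Theorems \ref{main} and \ref{flags}, followed by the applications.

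\section{Background}\label{sec background}

\subsection{Random walks and boundaries}

Throughout, $\mu$ is admissible and $\check\mu(g)=\mu(g^{-1})$. We work on $\Omega=\Gamma^{\Z}$ with the measure $\Pb=\mu^{\otimes\Z}$, and write $\omega=(g_k)_{k\in\Z}$. The shift $T$, which replaces $g_k$ by $g_{k+1}$, is mixing. The \emph{future} is $(g_k)_{k\geq1}$ and the \emph{past} is $(g_k)_{k\leq0}$. The $\mu$-walk $Z_n=g_1\cdots g_n$ depends on the future, and the $\check\mu$-walk $Z_{-n}=g_0^{-1}\cdots g_{1-n}^{-1}$ depends on the past.

\begin{Def}
A \emph{$\mu$-boundary} is a standard Borel $\Gamma$-space $B^+$ with a measurable map $\xi^+:\Omega\to B^+$, depending only on the future, such that $\xi^+(\omega)=g_1\xi^+(T\omega)$ almost surely. The \emph{Poisson boundary} is the $\mu$-boundary of which all others are factors.
\end{Def}

The law $\nu^+$ of $\xi^+$ is $\mu$-stationary, hence quasi-invariant. We realize a $\check\mu$-boundary $(B^-,\nu^-)$ by a map $\xi^-$ depending only on the past. The pair $\xi=(\xi^-,\xi^+)$ then takes values in $B=B^-\times B^+$, has law $m=\nu^-\otimes\nu^+$, and satisfies
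\begin{equation}\label{equiv}
\xi(T^n\omega)=Z_n(\omega)^{-1}\xi(\omega).
\end{equation}

A function $f$ on $\Gamma$ is \emph{harmonic} if $f(g)=\sum_h\mu(h)f(gh)$. The next lemma is classical.

\begin{lem}\label{harmonic}
Let $f$ be a bounded harmonic function.
\begin{enumerate}
\item Suppose that $f\geq0$ and that for every $\eps>0$ there is a finite set $F\subseteq\Gamma$ with $\min_{h\in F}f(gh)\leq\eps$ for all $g$. Then $f(1)=0$.
\item The function $f$ is invariant under the centre of $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $f(Z_n)$ is a bounded martingale, $\sum_n\Ex|f(Z_{n+\ell})-f(Z_n)|^2<\infty$ for every $\ell$. Every $h\in\Gamma$ is charged by some $\mu^{*\ell}$, so $f(Z_nh)-f(Z_n)\to0$ almost surely. In the first case this gives $\lim f(Z_n)\leq\eps$ for every $\eps$, and $f(1)=\Ex\lim f(Z_n)=0$. For $z$ central, $g\mapsto f(gz)$ is harmonic and its martingale has the same limit as that of $f$. Hence $f(z)=f(1)$, and we apply this to the left translates of $f$.
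\end{proof}

\subsection{Entropy}

We use the conditional entropy criterion in the following form.

\begin{thm}[{\cite[Theorems 4.5 and 4.6]{Ka}}]\label{kaim}
Let $H(\mu)<\infty$, let $B^+$ be a $\mu$-boundary, and put $p_n(g\mid\zeta)=\Pb(Z_n=g\mid\xi^+=\zeta)$. Then $-\frac1n\log p_n(Z_n\mid\xi^+)$ converges almost surely to a constant $h(B^+)\geq0$. This constant vanishes if and only if $B^+$ is the Poisson boundary.
\end{thm}

\begin{cor}\label{pin}
Let $H(\mu)<\infty$ and let $B^\pm$ be as above. Suppose that for every $\eps>0$ there are sets $F_n(\xi)\subseteq\Gamma$, depending measurably on $\xi\in B$, with $|F_n(\xi)|\leq e^{\eps n}$ for large $n$ and $\limsup_n\Pb(Z_n\in F_n(\xi))>0$. Then $B^+$ is the Poisson boundary.
\end{cor}

\begin{proof}
Suppose that $h=h(B^+)>0$ and take $\eps=h/4$. As $\xi^-$ is independent of $(Z_n,\xi^+)$, the event that $Z_n\in F_n(\xi)$ and $p_n(Z_n\mid\xi^+)\leq e^{-hn/2}$ has probability at most $e^{-hn/4}$ for large $n$. The second condition holds with probability tending to $1$. So $\Pb(Z_n\in F_n(\xi))\to0$, a contradiction.
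\end{proof}

\subsection{Semisimple groups over valued fields}\label{sec groups}

Let $k$ be $\C$ or a complete non-archimedean field with a countable dense subset. A $k$-vector space $V$ with a finite basis gets the Hermitian norm in the first case and the supremum norm in the second, and so does $\Lambda^2V$. The formula
\[
d(x,y)=\frac{\|x\wedge y\|}{\|x\|\,\|y\|}\leq1
\]
makes the projective space $\Pj(V)$ a complete separable metric space. For $g\in\GL(V)$ we put $s(g)=\|\Lambda^2g\|/\|g\|^2\leq1$. This is the ratio of the second singular value to the first.

Let $\bG$ be split semisimple of adjoint type, with split maximal torus $\bT$ and simple roots $\Delta$. For $\alpha\in\Delta$, fix an absolutely irreducible representation $V_\alpha$, defined over the prime field, whose highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. Fix a basis of weight vectors. Let $e_\alpha$ be the one of weight $\chi_\alpha$, let $V'_\alpha$ be the span of the others, and let $e^*_\alpha$ be the coordinate form with kernel $V'_\alpha$. We write $s_\alpha(g)$ for the value of $s$ in $V_\alpha$.

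Let $k=k_v$ for a place $v$ of a finitely generated field. A subset of $\bG(k)$ is \emph{bounded} if it is bounded in every $\End(V_\alpha)$. Determinants are equal to $1$, so the set of inverses is then bounded too. An element $t\in\bT(k)$ is \emph{dominant} if $|\alpha(t)|\geq1$ for all $\alpha\in\Delta$. For $\Theta\subseteq\Delta$, let $\bL$ be the standard Levi subgroup with simple roots $\Delta\setminus\Theta$, and let $\bQ^\pm$ be the two standard opposite parabolic subgroups with $\bQ^+\cap\bQ^-=\bL$. We use three standard facts \cite{Ja,BT}.

\begin{enumerate}
\item[(F1)] Every weight of $V'_\alpha$ is obtained from $\chi_\alpha-\alpha$ by subtracting simple roots. The reflected weight $\chi_\alpha-n_\alpha\alpha$, where $n_\alpha=\langle\chi_\alpha,\alpha^\vee\rangle>0$, is one of them. Hence $|\alpha(t)|^{-n_\alpha}\leq s_\alpha(t)\leq|\alpha(t)|^{-1}$ for dominant $t$.

\item[(F2)] The points $([e_\alpha])_{\alpha\in\Theta}\in\prod_\Theta\Pj(V_\alpha)$ and $([e^*_\alpha])_{\alpha\in\Theta}\in\prod_\Theta\Pj(V^*_\alpha)$ have stabilizers $\bQ^+(k)$ and $\bQ^-(k)$, and their $\bG(k)$-orbits $\Fl^+$ and $\Fl^-$ are closed. A pair $(([\varphi_\alpha]),([x_\alpha]))\in\Fl^-\times\Fl^+$ is \emph{opposite} if $\varphi_\alpha(x_\alpha)\neq0$ for all $\alpha\in\Theta$. By the Bruhat decomposition, the opposite pairs form one orbit, isomorphic to $\bG(k)/\bL(k)$. For $\alpha\in\Theta$, the group $\bL$ preserves $V'_\alpha$ and acts on $e_\alpha$ by a character, still denoted $\chi_\alpha$.

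\item[(F3)] There is a bounded subgroup $U$ of $\bL(k)$ such that every element of $\bL(k)$ can be written $utu'$, with $u,u'\in U$, $t\in\bT(k)$ and $|\beta(t)|\geq1$ for all $\beta\in\Delta\setminus\Theta$.
\end{enumerate}

Fact (F3) is the Cartan decomposition, and $\Theta=\emptyset$ gives the case $\bL=\bG$. The group $U$ is a maximal compact subgroup if $k=\C$, and the group of integral points otherwise. In the latter case $U$ is open, so the decomposition over $k_v$ follows by density from the one over finite extensions of $K_v$.

For $\Gamma<\bG(K)$ we set
\[
\Theta_v=\{\alpha\in\Delta:\ \inf_{\gamma\in\Gamma}s_\alpha(\gamma)=0\text{ at the place }v\}.
\]
By (F1) and (F3), these are the simple roots that are unbounded on the Cartan projection of $\Gamma$. We write $\bL_v$, $\bQ_v=\bQ_v^+$ and $\Fl_v^\pm$ for the objects attached to $\Theta_v$ and $k_v$.

\section{Uniqueness of the stationary measure}\label{sec stationary}

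\begin{Def}
A representation of $\Gamma$ on a space $V$ as in Section \ref{sec groups} is \emph{contracting} if its image is not contained in a finite union of proper subspaces of $\End(V)$, and $\inf_{\gamma\in\Gamma}s(\gamma)=0$.
\end{Def}

If $\Gamma$ is Zariski dense in $\bG$ and $\alpha\in\Theta_v$, then $V_\alpha$ and $V_\alpha^*$ are contracting over $k_v$. Indeed, the image of $\bG$ is an irreducible variety which spans the algebra of endomorphisms, by Burnside's theorem.

The following lemma, in the spirit of \cite{AMS}, replaces the compactness of projective space.

\begin{lem}\label{position}
Let $V$ be contracting and $\eta>0$. There are a finite set $F\subseteq\Gamma$ and $\delta>0$ such that, for all non-zero $h\in\End(V)$ and $x\in V$, the proportion of $a\in F$ with $\|hax\|<\delta\|h\|\|x\|$ is at most $\eta$.
\end{lem}

\begin{proof}
Let $D=\dim\End(V)$. By choosing its elements one at a time, we find $F$ with $|F|\geq D/\eta$ and $|F|\geq D$ such that any $D$ elements of $F$ form a basis of $\End(V)$. There is a constant $C$ bounding the coordinates, in all these bases, of every endomorphism of norm $1$. Given $h$ and $x$, there is a rank one operator $u$ with $\|u\|=1$ and $\|hux\|=\|h\|\|x\|$. Expanding $u$, we see that among any $D$ elements of $F$, one satisfies $\|hax\|\geq\|h\|\|x\|/CD$. Take $\delta=1/CD$.
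\end{proof}

Let $V_1,\dots,V_r$ be contracting representations of $\Gamma$, over possibly different fields. Equip $Y=\prod_j\Pj(V_j)$ with the sum $d$ of the distances. The Wasserstein distance $W$ on probability measures on $Y$ is complete and induces weak convergence. Put
\[
\bar\mu_n=\frac1n\sum_{j=1}^n\mu^{*j},\qquad b_n=\sup_{x,y\in Y}\sum_{g}\bar\mu_n(g)\,d(gx,gy).
\]

\begin{thm}\label{stationary}
We have $b_n\to0$, and there is a unique $\mu$-stationary measure $\nu$ on $Y$. Moreover:
\begin{enumerate}
\item $W(\bar\mu_n*\delta_y,\nu)\leq b_n$ for all $y\in Y$. In particular, $\nu$ is carried by every non-empty closed invariant subset.
\item Almost surely, $Z_n\nu$ converges to a Dirac mass $\delta_{\xi^+(\omega)}$. Thus $(Y,\nu)$ is a $\mu$-boundary.
\item The marginals of $\nu$ give zero mass to proper projective subspaces.
\end{enumerate}
\end{thm}

\begin{proof}
To prove that $b_n\to0$, we may assume that $Y=\Pj(V)$. If it fails, there are pairs $(x_n,y_n)$ such that the measures $\bar\mu_n*\delta_{(x_n,y_n)}$ have a weak-$*$ cluster point $\mathfrak m\in\ell^\infty(Y^2)^*$ with $\mathfrak m(d)>0$. The mean $\mathfrak m$ is stationary, so
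\[
f(g)=\mathfrak m\big((x,y)\mapsto d(gx,gy)\big)
\]
is a bounded harmonic function with $f(1)>0$.

Let $\eta>0$, take $F$ and $\delta$ from Lemma \ref{position}, and put $M=\max_{a\in F}\|a\|$. Choose $\gamma\in\Gamma$ with $s(\gamma)\leq\eta\delta^4/M^4$. Fix $g\in\Gamma$ and non-zero $x,y\in V$, and pick $a,a'\in F$ uniformly and independently. With probability at least $1-4\eta$, both $z=x$ and $z=y$ satisfy
\[
\|\gamma a'z\|\geq\delta\|\gamma\|\|z\|\quad\text{and}\quad\|ga\,\gamma a'z\|\geq\delta\|g\|\|\gamma a'z\|.
\]
In that case
\[
d(ga\gamma a'x,ga\gamma a'y)\leq\frac{\|g\|^2M^2\,\|\Lambda^2\gamma\|M^2}{\delta^4\|g\|^2\|\gamma\|^2}\leq\eta.
\]
The average of $d(ga\gamma a'x,ga\gamma a'y)$ over $(a,a')$ is therefore at most $5\eta$, for all $x$ and $y$. Applying $\mathfrak m$, we get $\min_{h\in F\gamma F}f(gh)\leq5\eta$ for every $g$. Lemma \ref{harmonic} gives $f(1)=0$, a contradiction.

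We return to the general case. For any two probability measures $\theta,\theta'$ on $Y$ we have $W(\bar\mu_n*\theta,\bar\mu_n*\theta')\leq b_n$. As the $\bar\mu_n$ commute, comparison with $\bar\mu_n*\bar\mu_{n'}*\delta_y$ gives $W(\bar\mu_n*\delta_y,\bar\mu_{n'}*\delta_y)\leq b_n+b_{n'}$. So $\bar\mu_n*\delta_y$ converges, and the limit $\nu$ is stationary. Any stationary measure equals its convolution by $\bar\mu_n$, hence is within $b_n$ of $\bar\mu_n*\delta_y$. This proves uniqueness and (1).

The measures $Z_n\nu$ form a martingale. They are almost surely tight by Doob's maximal inequality, so they converge weakly to a probability measure $\nu_\omega$, with $\Ex\,\nu_\omega=\nu$. The numbers $\Ex\iint d(Z_nx,Z_ny)\,d\nu\,d\nu$ converge to $\Ex\iint d(x,y)\,d\nu_\omega\,d\nu_\omega$, and their Ces\`aro means are at most $b_n$. Hence $\nu_\omega$ is a Dirac mass. This proves (2).

For (3), let $V'$ be a proper subspace of $V_j$, and let $\pi\neq0$ be an endomorphism vanishing on $V'$. The function $f(g)=\nu\{y:gy_j\subseteq V'\}$ is harmonic. Lemma \ref{position}, applied to $h=\pi g$, shows that the average of $f(ga)$ over $a\in F$ is at most $\eta$. So $f(1)=0$ by Lemma \ref{harmonic}.
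\end{proof}

\section{A criterion for maximality}\label{sec criterion}

In this section $\Gamma$ is any countable group, and $B=B^-\times B^+$ is the product of a $\check\mu$-boundary and a $\mu$-boundary, with the measure $m=\nu^-\otimes\nu^+$. A \emph{cocycle} is a measurable map $\sigma:\Gamma\times B\to\R^d$ with $\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi)$ almost everywhere. We use the supremum norm on $\R^d$.

\begin{thm}\label{criterion}
Let $H(\mu)<\infty$, and let $\sigma$ be a cocycle with the following two properties.
\begin{enumerate}
\item[(i)] For each sign, there are measurable maps $\sigma^\pm:\Gamma\times B^\pm\to\R^d$ and $c^\pm:B\to\R^d$ such that, almost everywhere,
\[
\sigma(g,\xi)=\sigma^\pm(g,\xi^\pm)+c^\pm(g\xi)-c^\pm(\xi).
\]
\item[(ii)] There is a set $A\subseteq B$ with $m(A)>0$ such that, for almost every $\xi\in A$, the set
\[
\Gamma_A(\xi)=\{h\in\Gamma:\ h\xi\in A,\ |\sigma(h,\xi)|\leq1\}
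\]
is finite.
\end{enumerate}
Then $B^+$ is the Poisson boundary of $(\Gamma,\mu)$.
\end{thm}

After shrinking $A$, we may assume that $|\Gamma_A(\xi)|\leq N$ and $|c^\pm(\xi)|\leq R$ on $A$, for some constants $N$ and $R$. Put
\[
X_n(\omega)=\sigma(Z_n^{-1},\xi(\omega)),\qquad E=\{\omega:\xi(\omega)\in A\}.
\]
By \eqref{equiv}, $X_{n+n'}=X_n+X_{n'}\circ T^n$. For $\omega\in E$, let $\tau(\omega)\geq1$ be the first return time to $E$. Define $J:\Omega\to\Z^d$ as the coordinatewise integer part of $X_\tau$ on $E$, and as $0$ outside $E$.

The next lemma is the key point. The variable $X_1$ need not have any moment, and its integer part is not assumed to have finite entropy.

\begin{lem}\label{key}
The random variable $J$ has finite entropy.
\end{lem}

\begin{proof}
For a word $w=(w_1,\dots,w_t)$ in $\Gamma$, with $t=|w|\geq1$, put $\mu(w)=\prod_i\mu(w_i)$. For $y\in\Z^d$, let
\[
p(w,y)=\Pb\big(\omega\in E,\ \tau=t,\ (g_1,\dots,g_t)=w,\ J=y\big).
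\]
It is enough to show that $\sum p\log(1/p)<\infty$.

Fix $w$, let $g=w_1\cdots w_t$, and consider the random variables
\[
U^-=\sigma^-(g^{-1},\xi^-(\omega)),\qquad U^+=\sigma^+(g^{-1},g\,\xi^+(T^t\omega)).
\]
The first depends only on $(g_k)_{k\leq0}$, and the second only on $(g_k)_{k>t}$. On the event defining $p(w,y)$, we have $\xi^+(\omega)=g\xi^+(T^t\omega)$, and both $\xi(\omega)$ and $g^{-1}\xi(\omega)$ lie in $A$. By (i), both $U^-$ and $U^+$ are then within $2R+1$ of $y$. Put $u^\pm(y)=\Pb(|U^\pm-y|\leq2R+1)$ and $r(w,y)=\sqrt{u^-(y)u^+(y)}$. Independence gives
\begin{equation}\label{square}
p(w,y)\leq\mu(w)\,r(w,y)^2\leq r(w,y)^2.
\end{equation}
Moreover $\sum_yu^\pm(y)\leq C:=(4R+3)^d$, so $\sum_yr(w,y)\leq C$ by the Cauchy--Schwarz inequality.

Let $q(w,y)=2^{-|w|}\mu(w)r(w,y)$, so that $\sum_{w,y}q\leq C$. Let $I$ be a finite set of pairs with $p>0$, and $H_I=\sum_Ip\log(1/p)$. We have $p\log(q/p)\leq q$, and $\log(1/r)\leq\frac12\log(1/p)$ by \eqref{square}. Therefore
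\[
H_I\leq C+\sum_Ip\log\frac1q\leq C+\sum_{w,y}p(w,y)\Big(|w|\log2+\log\frac1{\mu(w)}\Big)+\frac12H_I.
\]
Kac's formula states that $\int_E\sum_{k<\tau}\phi\circ T^k\,d\Pb=\int\phi\,d\Pb$ for $\phi\geq0$. Applied to $\phi=\log2-\log\mu(g_1)$, it shows that the middle sum equals $\log2+H(\mu)$. Hence $H_I\leq2(C+\log2+H(\mu))$ for every $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\Sigma_n=\sum_{k<n}J\circ T^k$. For an integer $L\geq1$, split $J$ into $J1_{|J|\leq L}$ and $J1_{|J|>L}$. The sum of $n$ shifts of the first part takes at most $(2Ln+1)^d$ values, so
\[
H(\Sigma_n)\leq d\log(2Ln+1)+nH(J1_{|J|>L}).
\]
By Lemma \ref{key}, the last entropy tends to $0$ as $L\to\infty$. Thus $H(\Sigma_n)=o(n)$.

Fix $\eps>0$, and let $\mathcal S_n$ be the set of values taken by $\Sigma_n$ with probability at least $e^{-\eps n/2}$. Then $|\mathcal S_n|\leq e^{\eps n/2}$, and $\Pb(\Sigma_n\in\mathcal S_n)\to1$ by Markov's inequality. On $E\cap T^{-n}E$, cutting $[0,n]$ at the visits to $E$ shows that $X_n-\Sigma_n\in[0,n)^d$. For $\xi\in A$, put
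\[
F_n(\xi)=\{g\in\Gamma:\ g^{-1}\xi\in A,\ \sigma(g^{-1},\xi)\in\mathcal S_n+[0,n)^d\},
\]
and let $F_n(\xi)$ be empty otherwise. By mixing,
\[
\liminf_n\Pb(Z_n\in F_n(\xi))\geq\lim_n\Pb(E\cap T^{-n}E)=m(A)^2>0.
\]

It remains to count. The set $\mathcal S_n+[0,n)^d$ is a union of at most $n^de^{\eps n/2}$ unit cubes. If $g,g'\in F_n(\xi)$ give values in the same cube, the cocycle relation shows that $g'^{-1}g\in\Gamma_A(g^{-1}\xi)$. As $m$ is quasi-invariant, for almost every $\xi$ each cube accounts for at most $N$ elements. So $|F_n(\xi)|\leq Nn^de^{\eps n/2}$, and Corollary \ref{pin} applies.
\end{proof}

\section{Identification of the Poisson boundary}\label{sec identification}

Until the proof of Theorem \ref{flags} is complete, $\Gamma<\bG(K)$ is as in that theorem.

\subsection{The Levi cocycle}

Let $S$ be any finite set of places, and $B^\pm=\prod_{v\in S}\Fl_v^\pm$. These are closed invariant subsets of products of projective spaces of contracting representations. By Theorem \ref{stationary}, $B^+$ carries a unique $\mu$-stationary measure $\nu^+$, and it is a $\mu$-boundary. Likewise $B^-$ is a $\check\mu$-boundary. By part (3) of the same theorem and Fubini's theorem, $m$-almost every $\xi\in B$ is opposite at every $v\in S$. From now on we only consider such pairs.

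For $v\in S$, (F2) and the existence of Borel sections for quotients of Polish groups give a Borel map $\xi\mapsto c_v(\xi)\in\bG(k_v)$ such that $c_v(\xi)$ sends the standard opposite pair to the component of $\xi$ at $v$. Then
\[
\lambda_v(g,\xi)=c_v(g\xi)^{-1}\,g\,c_v(\xi)
\]
lies in $\bL_v(k_v)$, and $\lambda_v(gh,\xi)=\lambda_v(g,h\xi)\lambda_v(h,\xi)$. We define a cocycle $\sigma$ with real components
\[
\sigma_{v,\alpha}(g,\xi)=\log|\chi_\alpha(\lambda_v(g,\xi))|_v\qquad(v\in S,\ \alpha\in\Theta_v).
\]

\begin{lem}\label{twosided}
The cocycle $\sigma$ satisfies condition (i) of Theorem \ref{criterion}.
\end{lem}

\begin{proof}
Fix $v$ and $\alpha$. Put $x_\xi=c_v(\xi)e_\alpha$ and $\varphi_\xi=e_\alpha^*\circ c_v(\xi)^{-1}$. The line of $x_\xi$ depends only on $\xi^+$, and that of $\varphi_\xi$ only on $\xi^-$. With $\chi=\chi_\alpha(\lambda_v(g,\xi))$, we have $gx_\xi=\chi x_{g\xi}$ and $\varphi_\xi\circ g^{-1}=\chi^{-1}\varphi_{g\xi}$. Hence
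\begin{align*}
\sigma_{v,\alpha}(g,\xi)&=\log\frac{\|gx_\xi\|}{\|x_\xi\|}-\log\|x_{g\xi}\|+\log\|x_\xi\|\\
&=-\log\frac{\|\varphi_\xi\circ g^{-1}\|}{\|\varphi_\xi\|}+\log\|\varphi_{g\xi}\|-\log\|\varphi_\xi\|.\qedhere
\end{align*}
\end{proof}

By inner regularity, we can fix a compact set $A\subseteq B$ of positive measure on which all the maps $c_v$ are bounded. Let $\Gamma_M$ be the set of $h\in\Gamma$ whose norm in $V_\alpha$ at $v$ is at most $M$, for all $\alpha\in\Delta$ and $v\in S$.

\begin{prop}\label{bounded}
There is $M$ such that $\Gamma_A(\xi)\subseteq\Gamma_M$ for almost every $\xi\in A$.
\end{prop}

\begin{proof}
Fix $v\in S$ and drop it from the notation. The cocycle $\sigma$ controls the characters of $\bL$, and we must control its semisimple part. For $l\in\bL(k)$, put
\[
r(l)=\max_{\alpha\in\Theta}\frac{\|l|_{V'_\alpha}\|}{|\chi_\alpha(l)|},
\]
with $r=0$ if $\Theta$ is empty. Let $n(l)$ be the larger of the norms of $l$ and $l^{-1}$ acting on the Lie algebra of $\bL$. Both functions are submultiplicative, and bounded on the group $U$ of (F3).

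\medskip\noindent\textbf{First step.} \emph{There are $\eps_0,C_0>0$ such that, if $\xi,h\xi\in A$ and $r(\lambda(h,\xi))\leq\eps_0$, then $n(\lambda(h,\xi))\leq C_0$.}

Write $\lambda(h,\xi)=utu'$ as in (F3). For $\eps_0$ small we get $r(t)\leq1$. For $\alpha\in\Theta$, the weight $\chi_\alpha-n_\alpha\alpha$ occurs in $V'_\alpha$, so $|\alpha(t)|\geq1$. Thus $t$ is dominant. Now $h=c(h\xi)utu'c(\xi)^{-1}$, and all the factors other than $t$ stay in a fixed bounded set. For $\beta\notin\Theta$, (F1) gives
\[
0<\inf_{\gamma\in\Gamma}s_\beta(\gamma)\leq s_\beta(h)\leq Cs_\beta(t)\leq C|\beta(t)|^{-1},
\]
with $C$ independent of $h$ and $\xi$. So the simple roots of $\bL$ are bounded above and below on $t$, which bounds $n(utu')$.

\medskip\noindent\textbf{Second step.} \emph{For almost every $\xi\in A$, there are elements $g\in\Gamma$ with $g^{-1}\xi\in A$ and $r(\lambda(g,g^{-1}\xi))$ arbitrarily small.}

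For $\alpha\in\Theta$, let $\xi^+_\alpha$ and $\nu_\alpha$ be the components of $\xi^+$ and $\nu^+$ in $\Pj(V_\alpha)$. By Theorem \ref{stationary}, $\Ex\int d(Z_ny,\xi_\alpha^+)\,d\nu_\alpha(y)\to0$. Choose a subsequence along which these numbers are summable for all $\alpha\in\Theta$. As $\nu_\alpha$ charges no proper subspace, each $V_\alpha$ has a basis $(y_i)$ such that, almost surely, $[Z_ny_i]\to\xi^+_\alpha(\omega)$ along the subsequence.

Let $E=\{\omega:\xi(\omega)\in A\}$. By mixing, almost every $\omega\in E$ satisfies $T^n\omega\in E$ for infinitely many $n$ in the subsequence. For these $n$, put
\[
l_n=\lambda(Z_n,Z_n^{-1}\xi(\omega))=c(\xi(\omega))^{-1}Z_n\,c(\xi(T^n\omega)),
\]
and decompose $c(\xi(T^n\omega))^{-1}y_i=a_{i,n}e_\alpha+w_{i,n}$ with $w_{i,n}\in V'_\alpha$. Since $c$ is bounded on $A$, the scalars $a_{i,n}$ are bounded, and every vector of norm at most $1$ in $V'_\alpha$ is a combination of the $w_{i,n}$ with bounded coefficients. The line through $a_{i,n}\chi_\alpha(l_n)e_\alpha+l_nw_{i,n}$ converges to $[e_\alpha]$, so $\|l_nw_{i,n}\|=o(|\chi_\alpha(l_n)|)$. Therefore $r(l_n)\to0$.

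\medskip\noindent\textbf{Conclusion.} Let $\xi$ be as in the second step, let $h\in\Gamma_A(\xi)$, and put $l=\lambda(h,\xi)$. Choose $g$ with $g^{-1}\xi\in A$ such that $l'=\lambda(g,g^{-1}\xi)$ and $ll'=\lambda(hg,g^{-1}\xi)$ both satisfy $r\leq\eps_0$. The first step applies to both, and gives $n(l)\leq C_0^2$. Write $l=utu'$ as in (F3). The roots $\beta\notin\Theta$ are then bounded above and below on $t$. For $\alpha\in\Theta$ we have $|\chi_\alpha(t)|=|\chi_\alpha(l)|\in[e^{-1},e]$, because $|\sigma(h,\xi)|\leq1$. These roots and weights together form a basis of the rational characters of $\bT$. So $t$, and hence $h$, lies in a bounded set independent of $\xi$ and $h$.
\end{proof}

\subsection{Choice of the places}\label{sec places}

Let $\mathcal R\subseteq K$ be a finitely generated ring containing the matrix entries of $\Gamma$ in all the $V_\alpha$. Let $K_0$ be the algebraic closure of the prime field in $K$. It is a finite field or a number field. Choose a normal projective variety over $K_0$ with function field $K$; it is a point if $K=K_0$. Each prime divisor defines a discrete place of $K$, trivial on $K_0$. Let $S_1$ be the finite set of those at which some element of $\mathcal R$ has a pole. Two facts follow from normality and projectivity:
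\begin{itemize}
\item for every $M$, the elements $f\in\mathcal R$ with $|f|_v\leq M$ for all $v\in S_1$ lie in a finite-dimensional $K_0$-subspace of $K$;
\item for $M=1$, they lie in $K_0$.
\end{itemize}

In positive characteristic, put $S_2=\emptyset$. In characteristic zero, the Nullstellensatz gives a $K_0$-homomorphism from $K_0[\mathcal R]$ to a number field. It shows that $\mathcal R\cap K_0\subseteq\mathcal O[1/N]$ for some integer $N\geq1$, where $\mathcal O$ is the ring of integers of $K_0$. Extend to $K$ each place of $K_0$ that is archimedean or divides $N$, by embedding $K$ in $\C$ or in a finite extension of $\Q_p$. Let $S_2$ be the resulting finite set. We take $S=S_1\cup S_2$.

The sets $\Gamma_M$ may still be infinite, as for $\SL_3(\Z[t])$ with $S=S_1$. The next proposition does not claim that they are finite, only that finitely many of their elements move a typical point into a given compact set.

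\begin{prop}\label{finite}
For every $M$ and almost every $\xi\in B$, the set $\{h\in\Gamma_M:h\xi\in A\}$ is finite.
\end{prop}

\begin{proof}
The group $\bG$ is the product of its simple factors. Let $\bG'$ be one of them, with simple roots $\Delta'$. It suffices to show that our set has finite projection to $\bG'$. For $\alpha\in\Delta'$, the representation $V_\alpha$ factors through $\bG'$. A non-trivial element of $\bG'(k_v)$ acts on it by a non-scalar matrix, since $\bG'(k_v)$ is a simple group.

\medskip\noindent\textbf{First case:} there are $v\in S_1$ and $\alpha\in\Theta_v\cap\Delta'$.

Let $x\in V_\alpha\otimes k_v$ span the corresponding component of $\xi^+$. The eigenvectors of a non-scalar matrix lie in finitely many proper subspaces. By Theorem \ref{stationary}(3), for almost every $\xi$, no element of $\Gamma$ with non-trivial projection to $\bG'$ fixes $[x]$. Fix such a $\xi$.

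Choose $M'$ with $\Gamma_M^{-1}\Gamma_M\subseteq\Gamma_{M'}$. The matrices of $\Gamma_{M'}$ in $V_\alpha$ lie in a finite-dimensional $K_0$-vector space $\mathcal E$ of matrices. For $\eps\geq0$, put
\[
\mathcal E_\eps=\{u\in\mathcal E:\ \|ux\wedge x\|_v\leq\eps\|x\|_v^2\}.
\]
As $v$ is ultrametric and trivial on $K_0$, this is a $K_0$-\emph{linear subspace} of $\mathcal E$. These subspaces decrease to $\mathcal E_0$ as $\eps\to0$, so $\mathcal E_\eps=\mathcal E_0$ for some $\eps>0$.

Let $h,h'\in\Gamma_M$ have distinct projections to $\bG'$. Then $h^{-1}h'$ does not fix $[x]$, so $\|h^{-1}h'x\wedge x\|_v>\eps\|x\|_v^2$. As $h^{\pm1}$ and $h'$ have bounded norm, $d(hx,h'x)\geq\eps'$ for some $\eps'>0$ independent of $h$ and $h'$. If $h\xi\in A$, then $[hx]$ lies in the projection of $A$ to $\Pj(V_\alpha\otimes k_v)$, which is compact. So there are only finitely many projections.

\medskip\noindent\textbf{Second case:} $\Theta_v\cap\Delta'=\emptyset$ for all $v\in S_1$.

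Take any $\alpha\in\Delta'$. By (F1) and (F3), the image of $\Gamma$ in $\GL(V_\alpha)$ is bounded at every $v\in S_1$. Its eigenvalues then have absolute value $1$ at these places, so its traces lie in $\mathcal R\cap K_0$. Choose $\gamma_1,\dots,\gamma_D\in\Gamma$ forming a basis of $\End(V_\alpha)$. The projection of $h\in\Gamma$ to $\bG'$ is determined by the numbers $\tr(h\gamma_i)\in\mathcal R\cap K_0$. If $K_0$ is finite, there are finitely many possibilities. Otherwise, for $h\in\Gamma_M$, these numbers lie in $\mathcal O[1/N]$ and are bounded at all the places of $K_0$ that are archimedean or divide $N$. Again there are finitely many possibilities.
\end{proof}

Note that $S_2$ can be omitted when the second case does not occur.

\subsection{Proof of Theorems \ref{flags} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{flags}]
Take $S$ as in Section \ref{sec places}, so that $\Fl=B^+$. The stationary measure exists and is unique by Theorem \ref{stationary}. The cocycle $\sigma$ satisfies condition (i) of Theorem \ref{criterion} by Lemma \ref{twosided}, and condition (ii) by Propositions \ref{bounded} and \ref{finite}. If $H(\mu)<\infty$, it follows that $\Fl$ is the Poisson boundary.
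\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbf H$ be the Zariski closure of $\Gamma$ over an algebraically closed field, and let $\bG$ be the adjoint semisimple quotient of its identity component $\mathbf H^0$. The kernel of $\Gamma\cap\mathbf H^0\to\bG$ is solvable and normal in $\Gamma$. By hypothesis it is central in $\Gamma\cap\mathbf H^0$ or finite. In both cases, there is a normal subgroup $\Gamma_0\subseteq\Gamma\cap\mathbf H^0$ of finite index in $\Gamma$ on which the map $\rho:\Gamma_0\to\bG$ has central kernel. The group $\bG$ is non-trivial, since $\Gamma$ is not virtually abelian. The image $\rho(\Gamma_0)$ is Zariski dense and finitely generated, so it lies in $\bG(K)$ for a finitely generated field $K$ over which $\bG$ is defined and split. Let $S$ be given by Theorem \ref{flags}, and put
\[
Y_0=\prod_{v\in S}\ \prod_{\alpha\in\Theta_v}\Pj(V_\alpha\otimes K_v).
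\]
Let $X_0$ be the product of the symmetric spaces or Bruhat--Tits buildings of the groups $\PGL(V_\alpha\otimes K_v)$. Each projective space is the set of vertices of one type in the boundary of the corresponding factor. Rays moving at the same speed in all factors give a $\Gamma_0$-equivariant embedding $Y_0\subseteq\bd X_0$.

Let $Y$ be the set of maps $\phi:\Gamma\to Y_0$ with $\phi(\gamma\gamma_0)=\gamma_0^{-1}\phi(\gamma)$ for $\gamma_0\in\Gamma_0$, and define $X$ from $X_0$ in the same way. These are products of $[\Gamma:\Gamma_0]$ copies of $Y_0$ and $X_0$. The group $\Gamma$ acts on them by left translation, and $Y\subseteq\bd X$ equivariantly. The subgroup $\Gamma_0$ acts on the factors of $Y$ through representations that are contracting over the fields $k_v$.

Let $\mu_0$ be the law of the walk at its first return to $\Gamma_0$. It is admissible on $\Gamma_0$, and the Poisson boundary $\Pi$ of $(\Gamma,\mu)$ is also that of $(\Gamma_0,\mu_0)$ \cite{Fu71}. By Theorem \ref{stationary}, there is a $\Gamma_0$-equivariant boundary map $\pi:\Pi\to Y_0$. The map
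\[
\Pi\to Y,\qquad b\mapsto\big(\gamma\mapsto\pi(\gamma^{-1}b)\big)
\]
is $\Gamma$-equivariant, so it defines a $\mu$-stationary measure $\nu$ on $Y$. Every $\mu$-stationary measure is $\mu_0$-stationary by optional stopping, so $\nu$ is unique by Theorem \ref{stationary}.

Assume that $H(\mu)<\infty$. The return time has finite mean, so $H(\mu_0)<\infty$ by Wald's identity. By Lemma \ref{harmonic}(2), $\Pi$ is also the Poisson boundary of $(\rho(\Gamma_0),\rho_*\mu_0)$. The unique stationary measure on $\prod_{v,\alpha}\Pj(V_\alpha\otimes k_v)$ is carried by both $\Fl$ and $Y_0$, by Theorem \ref{stationary}(1). Theorem \ref{flags} now says that $\pi$ is injective on a conull set. Hence so is the map $\Pi\to Y$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{universal}]
The group is finitely generated \cite{Su}. By Lemma \ref{harmonic}(2), we may replace it by its image in $\PGL_n$, which is Zariski dense. We take projective $d$-space as a model of $K=\Q(t_1,\dots,t_d)$, and $\mathcal R=\Z[1/N][t_1,\dots,t_d]$ for a suitable $N$. Then $S_1$ consists of the single place $|f|=e^{\deg f}$. For $1\leq i<n$ and $j\geq1$, the matrix $1+t_1^j(E_{1,2}+\dots+E_{i,i+1})$ has $i$ singular values equal to $e^j$, and the others are at most $1$. So every simple root belongs to $\Theta_v$. Only the first case of Proposition \ref{finite} occurs, and we may take $S=S_1$. The stationary measure is carried by the flags defined over $K_\infty$, by Theorem \ref{stationary}(1).
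\end{proof}

The next proof combines the upper semicontinuity of entropy \cite{AAV} with an observation of Silva \cite{Si}: a common model for the Poisson boundaries gives lower semicontinuity.

\begin{proof}[Proof of Corollary \ref{continuity}]
For each $n$, the number $nH(\mu_j)$ is the sum of $H(\mu_j^{*n})$ and of the conditional entropy of $(g_1,\dots,g_n)$ given $Z_n$. Both terms are lower semicontinuous by Fatou's lemma, and their sum converges. So $H(\mu_j^{*n})\to H(\mu^{*n})$. As $h(\mu)=\inf_nH(\mu^{*n})/n$, we get $\limsup h(\mu_j)\leq h(\mu)$.

Let $\nu_j$ and $\nu$ be the stationary measures on $\Fl$. Since $\mu_j\to\mu$ in total variation, the numbers $b_n$ and the measures $\bar\mu_n*\delta_y$ attached to $\mu_j$ converge to those attached to $\mu$. Theorem \ref{stationary}(1) gives $\limsup_jW(\nu_j,\nu)\leq2b_n$ for all $n$, so $\nu_j\to\nu$. By Theorem \ref{flags} and \cite{KV},
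\[
h(\mu_j)=\sum_g\mu_j(g)\,D(\nu_j\,\|\,g^{-1}\nu_j),
\]
where $D$ is the relative entropy, and the same holds for $\mu$. As $D$ is non-negative and jointly lower semicontinuous for weak convergence, $\liminf h(\mu_j)\geq h(\mu)$.
\end{proof}

Finally, we come back to rank one actions. Let $\Gamma$ act non-elementarily on a proper $\cat$ space $X$, with a rank one element, and fix $x\in X$. By \cite[Theorem 1.2 and Proposition 3.8]{LB}, the hitting measures $\nu^\pm$ make $\bd X$ a boundary for $\mu$ and for $\check\mu$, and almost every pair $\xi=(\xi^-,\xi^+)$ is joined by a geodesic that bounds no flat half-plane.

\begin{cor}\label{rankone}
In this setting, assume that $H(\mu)<\infty$. Suppose that there is a set $A$ of pairs, of positive measure, such that for almost every $\xi\in A$ and every $M$, only finitely many $h\in\Gamma$ satisfy $d(x,hx)\leq M$ and $h\xi\in A$. Then $(\bd X,\nu^+)$ is the Poisson boundary.
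\end{cor}

\begin{proof}
Let $b_\zeta$ be the Busemann function of $\zeta$ vanishing at $x$, and put $\sigma(g,\xi)=b_{\xi^+}(g^{-1}x)$. The number $c(\xi)=\inf_X(b_{\xi^+}+b_{\xi^-})$ is finite when $\xi^\pm$ are joined by a geodesic, and
\[
\sigma(g,\xi)=-b_{\xi^-}(g^{-1}x)-c(g\xi)+c(\xi).
\]
This gives condition (i). After shrinking $A$, there is $R$ such that, for $\xi\in A$, the geodesics joining $\xi^-$ to $\xi^+$ meet the $R$-ball around $x$ and lie within $R$ of each other. If $h\in\Gamma_A(\xi)$, then $x$ and $h^{-1}x$ are within $2R$ of one such geodesic, and the values of $b_{\xi^+}$ at these two points differ by at most $1$. So $d(x,hx)\leq8R+1$, and condition (ii) holds.
\end{proof}

For proper actions the hypothesis is automatic, and one recovers the theorem of \cite{CFFT1} in this case.

Two questions remain outside our method. The first is the case of linear groups that are not finitely generated, such as $\SL_n(\Q)$, where infinitely many places contribute. The second is the case of a proper action on an arbitrary $\cat$ space without rank one isometries. There we do not know how to produce the cocycle required by Theorem \ref{criterion}, because the limit points in the past and in the future are not known to span a flat when $\mu$ has no moment.

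\begin{thebibliography}{CFFT25}

\bibitem[AMS95]{AMS} H. Abels, G. Margulis and G. Soifer, Semigroups containing proximal linear maps, \emph{Israel J. Math.} 91 (1995).

\bibitem[AAV13]{AAV} G. Amir, O. Angel and B. Vir\'ag, Amenability of linear-activity automaton groups, \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem[BDL17]{BDL} U. Bader, B. Duchesne and J. L\'ecureux, Almost algebraic actions of algebraic groups and applications to algebraic representations, \emph{Groups Geom. Dyn.} 11 (2017).

\bibitem[BQ16]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BS11]{BS} S. Brofferio and B. Schapira, Poisson boundary of $\GL_d(\Q)$, \emph{Israel J. Math.} 185 (2011).

\bibitem[BT72]{BT} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local I, \emph{Publ. Math. IH\'ES} 41 (1972).

\bibitem[CFFT22]{CFFT1} K. Chawla, B. Forghani, J. Frisch and G. Tiozzo, The Poisson boundary of hyperbolic groups without moment conditions, arXiv:2209.02114.

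\bibitem[CFFT25]{CFFT2} K. Chawla, B. Forghani, J. Frisch and G. Tiozzo, The Poisson boundary of discrete subgroups of semisimple Lie groups without moment conditions, preprint, 2025.

\bibitem[CF25]{CF} K. Chawla and J. Frisch, Non-realizability of a Poisson boundary, preprint, 2025.

\bibitem[EF22]{EF} A. Erschler and J. Frisch, Poisson boundary of group extensions, preprint, 2022.

\bibitem[FS23]{FS} J. Frisch and E. Silva, The Poisson boundary of wreath products, preprint, 2023.

\bibitem[Fur71]{Fu71} H. Furstenberg, Random walks and discrete subgroups of Lie groups, in \emph{Advances in Probability and Related Topics} 1, Dekker, 1971.

\bibitem[Fur73]{Fu73} H. Furstenberg, Boundary theory and stochastic processes on homogeneous spaces, \emph{Proc. Sympos. Pure Math.} 26 (1973).

\bibitem[GHW05]{GHW} E. Guentner, N. Higson and S. Weinberger, The Novikov conjecture for linear groups, \emph{Publ. Math. IH\'ES} 101 (2005).

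\bibitem[GR85]{GR} Y. Guivarc'h and A. Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem[Jan03]{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kai00]{Ka} V. Kaimanovich, The Poisson formula for groups with hyperbolic properties, \emph{Ann. of Math.} 152 (2000).

\bibitem[KV83]{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem[KM99]{KM} A. Karlsson and G. Margulis, A multiplicative ergodic theorem and nonpositively curved spaces, \emph{Comm. Math. Phys.} 208 (1999).

\bibitem[LB22]{LB} C. Le Bars, Random walks and rank one isometries on CAT(0) spaces, arXiv:2205.07594.

\bibitem[Led85]{Le} F. Ledrappier, Poisson boundaries of discrete groups of matrices, \emph{Israel J. Math.} 50 (1985).

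\bibitem[MT21]{MT} J. Maher and G. Tiozzo, Random walks, WPD actions, and the Cremona group, \emph{Proc. Lond. Math. Soc.} 123 (2021).

\bibitem[Sil25]{Si} E. Silva, Continuity of asymptotic entropy on wreath products, preprint, 2025.

\bibitem[Sus77]{Su} A. Suslin, On the structure of the special linear group over polynomial rings, \emph{Math. USSR Izv.} 11 (1977).

\end{thebibliography}

\end{document}
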